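# Steady Navier–Stokes flows with arbitrarily large scale-critical forces in dimensions n ≥ 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge4$. We prove that the steady Navier–Stokes equations on $\mathbb R^n$ have a solution $u\in L^{n,\infty}$ for every force $f$ in the scale-invariant space $L^{n/3,\infty}$. No smallness, homogeneity or smoothness is assumed. The solution can be chosen to have every scaling and rotational symmetry of $f$. Every solution in $L^{n,\infty}$ satisfies $|u|\le C(Mf)^{1/3}$, where $M$ is the maximal operator and $C$ depends only on $n$ and a bound for $\|f\|_{L^{n/3,\infty}}$. The known existence theorems for self-similar solutions with Lipschitz homogeneous forces are a special case.

## 1. Introduction

We study

$$-\Delta u+(u\cdot\nabla)u+\nabla P=f,\qquad \operatorname{div}u=0\qquad\text{in }\mathbb R^n,\ n\ge4. \tag{1.1}$$

Write $\|h\|_{q,\infty}=\sup_{t>0}t\,|\{|h|>t\}|^{1/q}$. The scaling $u\mapsto\lambda u(\lambda\cdot)$, $f\mapsto\lambda^3f(\lambda\cdot)$ preserves (1.1) and the norms $\|u\|_{n,\infty}$ and $\|f\|_{n/3,\infty}$. If $h$ is homogeneous of degree $-k$, then

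$$\|h\|_{n/k,\infty}^{n/k}=\frac1n\int_{S^{n-1}}|h|^{n/k}. \tag{1.2}$$

### Previous results

*Large homogeneous forces.* For $n=4$, Shi [18] constructed a self-similar, that is $(-1)$-homogeneous, weak solution for every $(-3)$-homogeneous $f\in L^{4/3,\infty}$.

Bang, Gui, Liu, Wang and Xie [1] treated $4\le n\le16$ and $(-3)$-homogeneous forces that are Lipschitz on $S^{n-1}$. They proved existence of a self-similar solution with a $C^{2,\alpha}(S^{n-1})$ bound. They also proved uniqueness among self-similar solutions when the Lipschitz norm is small. Gui, Liu, Wang and Xie [9] and, independently, Ma [16] removed the restriction $n\le16$, under the same hypotheses on $f$. To my knowledge these are the best results to date.

*Large forces with finite-energy solutions.* Following Frehse and Růžička [8] and Struwe [19], Li and Yang [15] constructed regular solutions for bounded compactly supported forces when $5\le n\le15$. Wang and Yang [20] treated $n\ge16$ and $f\in L^\infty\cap L^{2n/(n+2)}$.

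*Small or zero forces.* Small forces in critical spaces are handled by contraction arguments [12, 13, 17]. For $f=0$ and $n\ge4$, solutions with $|u|\le C/|x|$ vanish [2]. See [3, 10] for related rigidity theorems.

The large-data theorems above use either finite energy or the reduction to the sphere. Neither is available for a general force with $|f|\le L|x|^{-3}$.

### Results

A *solution* is a divergence-free $u\in L^2_{\rm loc}(\mathbb R^n;\mathbb R^n)$ such that

$$\int\big(u\cdot\Delta\varphi+u_iu_j\partial_j\varphi_i+f\cdot\varphi\big)=0$$

for all divergence-free $\varphi\in C_c^\infty(\mathbb R^n;\mathbb R^n)$. Let $\langle h\rangle_B$ be the average of $h$ over $B$, and put

$$Mh(x)=\sup_{r>0}\langle|h|\rangle_{B_r(x)},\qquad [h]_{s,k}=\sup_{x,\,r>0}r^k\langle|h|^s\rangle_{B_r(x)}^{1/s}.$$

Let $\mathcal X$ be the space defined by $\|u\|_{\mathcal X}=\|u\|_{4,\infty}$ if $n=4$, and by $\|u\|_{\mathcal X}=[u]_{4,1}$ if $n\ge5$. In both cases $L^{n,\infty}\subset\mathcal X$.

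For a subgroup $G$ of $(0,\infty)\times O(n)$, call a velocity $u$, or a force $f$, *$G$-invariant* if, respectively,

$$u(x)=\lambda Q^{T}u(\lambda Qx),\qquad f(x)=\lambda^3Q^{T}f(\lambda Qx)\qquad\text{for all }(\lambda,Q)\in G .$$

**Theorem 1.1.** *Let $n\ge4$ and $\|f\|_{n/3,\infty}\le A<\infty$.*

**(a)** *There is a solution $u\in L^{n,\infty}$. If $f$ is $G$-invariant, then $u$ can be chosen $G$-invariant.*

**(b)** *Every solution $u\in\mathcal X$ satisfies*

$$|u(x)|\le C(n,A)\,\big(Mf(x)\big)^{1/3}\qquad\text{for a.e. }x. \tag{1.3}$$

**(c)** *Every solution $u\in\mathcal X$ satisfies, for $1<q<\infty$,*

$$\|u\|_{3q}^3+\|\nabla u\|_{3q/2}^{3/2}+\|\nabla^2u\|_q\le C(n,q,A)\|f\|_q,$$

*and the same inequality with weak Lebesgue norms. On an open set where $f$ is locally bounded, $u\in W^{2,q}_{\rm loc}$ for all $q<\infty$. Where $f\in C^{k,\alpha}_{\rm loc}$, with $k\ge0$ and $0<\alpha<1$, we have $u\in C^{k+2,\alpha}_{\rm loc}$.*

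**(d)** *There is $\varepsilon_n>0$ such that the solution is unique in $\mathcal X$ if $\|f\|_{n/3,\infty}\le\varepsilon_n$.*

**Corollary 1.2 (self-similar solutions).** *Let $n\ge4$, and let $f$ be $(-3)$-homogeneous with $f|_{S^{n-1}}\in L^{n/3}(S^{n-1})$. There is a self-similar solution with $u|_{S^{n-1}}\in W^{2,n/3}(S^{n-1})$. If $f\in C^{k,\alpha}(S^{n-1})$, then*

$$\|u\|_{C^{k+2,\alpha}(S^{n-1})}\le C\big(n,k,\alpha,\|f\|_{C^{k,\alpha}(S^{n-1})}\big).$$

*If $\|f\|_{L^{n/3}(S^{n-1})}\le\varepsilon_n$, then $u$ is the only solution in $L^{n,\infty}$, self-similar or not. This remains true if the equations are imposed only on $\mathbb R^n\setminus\{0\}$.*

**Corollary 1.3 (critical decay).** *Let $n\ge4$ and $|f(x)|\le L|x|^{-3}$, with $L$ arbitrary. There is a solution with $|u(x)|\le C(n,L)/|x|$. If $f(x)=\lambda^3f(\lambda x)$ for one $\lambda>1$, then $u$ can be chosen with $u(x)=\lambda u(\lambda x)$. The constant does not depend on $\lambda$.*

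Corollary 1.2 contains the main theorem of [1] and its extensions in [9, 16]. We go beyond those results in four ways.

1. Homogeneity is removed. Discretely self-similar forces, rotated self-similar forces and forces with no symmetry are all covered.
2. For homogeneous forces, Lipschitz regularity is replaced by $L^{n/3}(S^{n-1})$. This extends Shi's class of forces to every dimension $n\ge4$.
3. Uniqueness needs smallness only in $L^{n/3,\infty}$, and holds among solutions of any size and without symmetry.
4. The pointwise estimate (1.3) holds for all solutions in $\mathcal X$.

### Method

The main step is the following bound.

**Proposition 1.4.** *Let $n\ge4$ and $\|f\|_{n/3,\infty}\le A$. Every solution $u\in\mathcal X$ satisfies $\|u\|_{\mathcal X}\le C(n)(1+A)^{450}$. If $f=0$, then $u=0$.*

For $n\ge5$ we use two tools going back to Frehse and Růžička [8]: duality for the head-pressure equation, and a radial identity for the pressure. Versions of the second are also used in [2, 20]. Two new steps replace self-similarity.

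* On an annulus around a ball that almost maximizes a scale-invariant quantity, the radial velocity and the negative part of the head pressure are controlled by a bound for its positive part.
* On that annulus, the *reciprocal* of the dual solution is controlled by the radial velocity alone. This gives a vorticity bound that is sublinear in $u$.

For $n=4$ we apply a Saint-Venant argument in the style of Ladyzhenskaya and Solonnikov [14] to dyadic frequencies. It uses locality of the energy flux, as in [4].

## 2. Preliminaries

Constants $C$ depend only on $n$ and on fixed exponents. Subscripts indicate further dependence. Put $I_jh=|x|^{j-n}*h$ and $\dot H^1=\{w\in L^{2n/(n-2)}:\nabla w\in L^2\}$. The letter $T$ denotes any Fourier multiplier that is smooth away from $0$ and homogeneous of degree $0$.

We use the standard bounds for $M$, $T$ and $I_j$ on Lebesgue and weak Lebesgue spaces, and the embedding

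$$[h]_{s,k}\le C\|h\|_{n/k,\infty}\qquad(1\le s<n/k).$$

In particular $[u]_{3,1}\le C\|u\|_{\mathcal X}$. Splitting $h$ at $B_{2r}(x)$ gives, for $S=T$ or $S=M$ and $1<s<\infty$,

$$\langle|Sh|^s\rangle_{B_r(x)}^{1/s}\le C\sum_{j\ge1}\langle|h|^s\rangle_{B_{2^jr}(x)}^{1/s}. \tag{2.1}$$

Thus $T$ and $M$ are well defined and bounded for the norms $[\,\cdot\,]_{s,k}$ with $s>1$, $k>0$.

For $0<j<k<n$, dyadic decomposition of the kernel gives

$$[I_jh]_{1,k-j}\le C[h]_{1,k},\qquad I_j|h|\le C[h]_{1,k}^{j/k}(Mh)^{1-j/k}. \tag{2.2}$$

The second estimate is Hedberg's inequality [11] in Morrey form. For $v\in W^{1,1}_{\rm loc}$, the pointwise Poincaré inequality gives, for a.e. $x$ and all $\rho>0$,

$$|v(x)|\le C\rho\,M(1_{B_\rho(x)}\nabla v)(x)+\langle|v|\rangle_{B_\rho(x)}. \tag{2.3}$$

We also use the Coifman–Rochberg inequality [6],

$$\langle(Mh)^\theta\rangle_{B_r(x)}\le C\,(Mh(x))^\theta\qquad(0<\theta<1), \tag{2.4}$$

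and the Fefferman–Phong inequality [7, 5],

$$\|vw\|_2\le C[v]_{s,1}\|\nabla w\|_2\qquad(2<s\le n,\ w\in\dot H^1). \tag{2.5}$$

Let $\Gamma$ be the fundamental tensor of the Stokes system. It is smooth away from $0$ and homogeneous of degree $2-n$. Put $\mathcal B(v,w)_i=\partial_k\Gamma_{ij}*(v_kw_j)$. With $\mathbb P$ the Leray projection, define

$$g=\mathbb Pf,\qquad p=\partial_i\partial_j(-\Delta)^{-1}(u_iu_j),\qquad H=p+\tfrac12|u|^2 .$$

Then $\|g\|_{n/3,\infty}\le CA$ and $\operatorname{div}g=0$.

**Lemma 2.1.** *A field $u\in\mathcal X$ is a solution if and only if*

$$u=\Gamma*f-\mathcal B(u,u). \tag{2.6}$$

*In that case*

$$\nabla u=\nabla\Gamma*f+T(u\otimes u),\qquad \nabla^2u=T(f-u\cdot\nabla u), \tag{2.7}$$

$$-\Delta u+u\cdot\nabla u+\nabla p=g\quad\text{a.e.} \tag{2.8}$$

*If $n=4$, then $\nabla u,p\in L^{2,\infty}$ and $\nabla^2u,\nabla p\in L^{4/3,\infty}$. If $n\ge5$, then*

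$$[\nabla u]_{2,2}+[H]_{2,2}+[\nabla^2u]_{4/3,3}+[\nabla H]_{4/3,3}<\infty. \tag{2.9}$$

*Proof.* By (2.2), the right side of (2.6) has finite $[\,\cdot\,]_{1,1}$ norm. It solves the Stokes system with data $f-\operatorname{div}(u\otimes u)$. So (2.6) implies that $u$ is a solution.

Conversely, let $u$ be a solution, and let $w$ be the difference of the two sides of (2.6). Then $\operatorname{div}w=0$ and $\Delta(\partial_iw_j-\partial_jw_i)=0$, so $\Delta^2w=0$. Being tempered, $w$ is a polynomial. Since $[w]_{1,1}<\infty$, it vanishes.

Differentiating (2.6) gives the first formula in (2.7), and gives (2.8) in distributions. Hence $\nabla u$ and $p$ lie in $L^{2,\infty}$ if $n=4$, and have finite $[\,\cdot\,]_{2,2}$ norm if $n\ge5$. By Hölder's inequality, $u\cdot\nabla u\in L^{4/3,\infty}$ in the first case and $[u\cdot\nabla u]_{4/3,3}<\infty$ in the second. The same uniqueness argument gives $u=\Gamma*(f-u\cdot\nabla u)$. This yields the formula and bounds for $\nabla^2u$, and (2.8) then bounds $\nabla p$. ∎

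## 3. Proof of Proposition 1.4 for n ≥ 5

Let $u\in\mathcal X$ be a solution, and put

$$m=[u]_{2,1},\qquad\mu=1+A+m .$$

These numbers are unchanged by translations and by the Navier–Stokes scaling. Write

$$\omega_{ij}=\partial_iu_j-\partial_ju_i,\qquad|\omega|^2=\sum_{i<j}\omega_{ij}^2,\qquad u_\nu=u\cdot\frac{x}{|x|}.$$

Locally $u\in L^4\cap W^{1,2}\cap W^{2,4/3}$, so the product rules below follow by mollification. Multiplying (2.8) by $u$ gives

$$-\Delta\tfrac{|u|^2}{2}+|\nabla u|^2+\operatorname{div}(Hu)=g\cdot u. \tag{3.1}$$

Adding $-\Delta p=\partial_iu_j\,\partial_ju_i$ gives

$$-\Delta H+u\cdot\nabla H+|\omega|^2=g\cdot u. \tag{3.2}$$

### 3.1. A rough energy estimate

**Lemma 3.1.** *We have $[u]_{4,1}\le C\mu^{3/2}$. Moreover, with $U=C\mu^{1.01}\ge\mu$,*

$$\|uw\|_2\le U\|\nabla w\|_2\qquad(w\in\dot H^1). \tag{3.3}$$

*Proof.* Let $d=[\nabla u]_{2,2}<\infty$. Optimizing $\rho$ in (2.3) gives $|u|^2\le Cm\,M(\nabla u)$. By (2.1),

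$$[u]_{4,1}^2+[H]_{2,2}\le Cmd .$$

Test (3.1) with a standard cutoff for an arbitrary ball, and use $[g]_{4/3,3}\le CA$. This gives

$$d^2\le C\big(m^2+m^2d+A(md)^{1/2}\big).$$

Hence $d\le C\mu^2$ and $[u]_{4,1}\le C\mu^{3/2}$. For $s=200/99$, Hölder's inequality gives

$$[u]_{s,1}\le m^{49/50}[u]_{4,1}^{1/50}\le C\mu^{1.01}.$$

Now apply (2.5). ∎

### 3.2. The dual problem

Let $b=b_\delta$ be the convolution of $u$ with a standard nonnegative mollifier at scale $\delta$. It is smooth and divergence free, $[b]_{4,1}\le[u]_{4,1}$, and $b\to u$ in $L^4_{\rm loc}$ as $\delta\to0$. By Jensen's inequality and translation invariance, (3.3) holds for $b$ with the same $U$.

**Lemma 3.2.** *Let $\chi\in C_c^\infty(B_8)$, with $0\le\chi\le1$ and $\chi\not\equiv0$. There is a smooth positive $\phi=\phi_\delta\in\dot H^1$ with*

$$-\Delta\phi-b\cdot\nabla\phi=\chi .$$

*With constants independent of $\delta$, $\chi$ and $U$,*

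$$\|\phi^\beta\|_{\dot H^1}\le C_\beta\quad(\tfrac12<\beta\le1),\qquad\|\phi\|_q\le C_q\quad(\tfrac n{n-2}<q\le\infty), \tag{3.4}$$

$$\phi(x)\le C(1+|x|/U)^{3-n}. \tag{3.5}$$

*Proof.* If $\Psi$ is Lipschitz and $\Psi(0)=0$, then $\int(b\cdot\nabla w)\Psi(w)=0$ for $w\in C_c^\infty$. By (3.3) and density, this holds for all $w\in\dot H^1$. The Lax–Milgram theorem therefore gives a solution $\phi\in\dot H^1$. It is smooth by elliptic regularity, and

$$\int\Psi'(\phi)|\nabla\phi|^2=\int\chi\Psi(\phi). \tag{3.6}$$

Taking $\Psi(t)=\min(t,0)$ gives $\phi\ge0$. The strong maximum principle gives $\phi>0$.

Next take $\Psi(t)=(t-k)_+$ with $k\ge0$, and put $e(k)=|B_8\cap\{\phi>k\}|$. The Sobolev and Hölder inequalities give

$$\|(\phi-k)_+\|_{2n/(n-2)}\le Ce(k)^{\frac{n+2}{2n}},\qquad e(l)\le C(l-k)^{-\frac{2n}{n-2}}e(k)^{\frac{n+2}{n-2}}\quad(l>k).$$

Stampacchia's iteration gives $e(k)=0$ for some $k\le C$. The first inequality then gives $\phi\le C$ on $\mathbb R^n$.

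Now take $\Psi(t)=(t_++\tau)^{2\beta-1}-\tau^{2\beta-1}$ with $0<\tau\le1$. Then (3.6) bounds $(\phi+\tau)^\beta-\tau^\beta$ in $\dot H^1$ by $C_\beta$. Letting $\tau\to0$ and using the Sobolev inequality proves (3.4).

It remains to prove (3.5) at a point $x_0$ with $|x_0|=4R\ge16U$. On $B_{2R}(x_0)$ we have $\chi=0$. Let $t\ge t_0:=n/(n-3)$, $w=\phi^{t/2}$ and $\eta\in C_c^\infty(B_{2R}(x_0))$. Testing with $\eta^2\phi^{t-1}$ gives

$$\begin{aligned}\frac{2(t-1)}t\|\eta\nabla w\|_2^2&=-2\int\eta w\nabla w\cdot\nabla\eta-\int w^2\eta\,b\cdot\nabla\eta\\&\le\big(2\|\eta\nabla w\|_2+U\|\nabla(\eta w)\|_2\big)\|w\nabla\eta\|_2 .\end{aligned}$$

Thus $\|\nabla(\eta w)\|_2\le CU\|w\nabla\eta\|_2$, uniformly in $t\ge t_0$. With $t_j=t_0(\frac n{n-2})^j$ and $D_j=B_{(1+2^{-j})R}(x_0)$, the Sobolev inequality gives

$$\|\phi\|_{L^{t_{j+1}}(D_{j+1})}\le(C2^jU/R)^{2/t_j}\|\phi\|_{L^{t_j}(D_j)}.$$

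Since $\sum_{j\ge0}2/t_j=n-3$ and $\|\phi\|_{t_0}\le C$, iteration yields $\phi(x_0)\le C(U/R)^{n-3}$. ∎

**Lemma 3.3.** *There is $C_1=C_1(n)$ such that, for every $\chi$ as in Lemma 3.2,*

$$\int H\chi+\limsup_{\delta\to0}\int|\omega|^2\phi_\delta\le C_1A\mu^{1.33}. \tag{3.7}$$

What matters about the exponent is that $1.33<4/3$.

*Proof.* Let $\zeta$ be a standard cutoff, equal to $1$ on $B_R$ and supported in $B_{2R}$, with $R>8$. Integration by parts shows that the distribution $-\Delta H+b\cdot\nabla H$, applied to $\zeta\phi$, equals

$$\int H\chi+\int\phi\,\big(2\nabla H\cdot\nabla\zeta+H\Delta\zeta-Hb\cdot\nabla\zeta\big).$$

By (2.9) and (3.5), the last integral is $O(1/R)$, with a constant that may depend on $u$.

The functions $|\omega|^2$, $|g||u|$ and $|b-u||\nabla H|$ have $[\,\cdot\,]_{1,4}$ norms bounded independently of $\delta$. Their integrals against $\phi$ outside $B_R$ are therefore $O(1/R)$, uniformly in $\delta$. Using (3.2) and letting $R\to\infty$, we get

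$$\int H\chi+\int|\omega|^2\phi=\int(g\cdot u)\phi+\int\phi\,(b-u)\cdot\nabla H .$$

The last term tends to $0$ as $\delta\to0$, by the uniform tail bound and the convergence $b\to u$ in $L^4_{\rm loc}$.

It remains to estimate the force term. Split $g$ at height $\|g\|_{n/3,\infty}$. For $1<q_0<\frac n{n-3}<q_1$, this gives

$$\int|g||u|\phi\le CA\big(\|u\phi\|_{q_0}+\|u\phi\|_{q_1}\big).$$

Take $q_0=\frac n{n-2}$ and $\beta=\frac{n-1}{2(n-2)}\in(\frac12,1)$. Since $(1-\beta)\frac{2n}{n-4}>\frac n{n-2}$, estimates (3.3) and (3.4) give

$$\|u\phi\|_{q_0}\le\|u\phi^\beta\|_2\,\|\phi^{1-\beta}\|_{2n/(n-4)}\le CU .$$

They also give $\|u\phi\|_2\le CU$. Summing over dyadic annuli with (3.5), and using Lemma 3.1, we obtain

$$\|u\phi\|_4^4\le C[u]_{4,1}^4U^{n-4}\le CU^{n+2}.$$

Let $\theta=\frac5{4(n-2)}$ and $\frac1{q_1}=\frac{1-\theta}2+\frac\theta4$. For $n\ge6$ we have $q_1>2\ge\frac n{n-3}$. For $n=5$ we have $q_1=\frac{48}{19}>\frac52$. By interpolation,

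$$\|u\phi\|_{q_1}\le CU^{1+\theta(n-2)/4}=CU^{21/16}.$$

Finally, $1.01\cdot\frac{21}{16}<1.33$. ∎

Fix any number $K>C_1A\mu^{1.33}$. Letting $\chi$ approximate the indicator of $B_8\cap\{H>0\}$ in (3.7), and then translating and scaling, we obtain

$$\int_{B_8}H_+\le K,\qquad\int_{B_r(x)}H_+\le Kr^{n-2}\quad\text{for all }x,r. \tag{3.8}$$

### 3.3. Two estimates on an annulus

Put $\Omega_j=\{j<|x|<9-j\}$ for $j=1,2,3,4$.

**Lemma 3.4.** *We have*

$$\|\omega\|_{L^{4/3}(\Omega_3)}^2\le C\Big(K+\int_{\Omega_1}H_-\Big)\big(1+\|u_\nu\|_{L^2(\Omega_1)}\big).$$

*Proof.* In Lemma 3.2, choose $\chi$ supported in $\Omega_1$ and equal to $1$ on $\Omega_2$. By (3.7),

$$\limsup_{\delta\to0}\int|\omega|^2\phi\le K+\int_{\Omega_1}H_- .$$

The smooth function $\psi=1/\phi$ satisfies

$$\Delta\psi+b\cdot\nabla\psi=\chi\psi^2+2\phi^{-3}|\nabla\phi|^2\ge\chi\psi^2 .$$

Let $\eta\in C_c^\infty(\Omega_2)$ be radial, with $0\le\eta\le1$ and $\eta=1$ on $\Omega_3$. Only the radial component of $b$ appears in $b\cdot\nabla\eta$. Hence

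$$\int\psi^2\eta^4\le\int\psi\,\big(\Delta(\eta^4)-b\cdot\nabla(\eta^4)\big)\le C\int\psi\eta^2(1+|b_\nu|).$$

By Cauchy–Schwarz, $\|\psi\|_{L^2(\Omega_3)}\le C(1+\|b_\nu\|_{L^2(\Omega_2)})$. Hölder's inequality gives

$$\|\omega\|_{L^{4/3}(\Omega_3)}^2\le\|\psi\|_{L^2(\Omega_3)}\int|\omega|^2\phi .$$

Let $\delta\to0$. ∎

**Lemma 3.5.** *For every $\varepsilon>0$ there is $C_\varepsilon$ such that every divergence-free $v\in W^{1,2}_{\rm loc}(\mathbb R^n)$ with $[v]_{2,1}<\infty$ satisfies*

$$\|v\|_{L^2(\Omega_4)}\le\varepsilon[v]_{2,1}+C_\varepsilon\big(\|\omega(v)\|_{L^{4/3}(\Omega_3)}+\|v_\nu\|_{L^2(\Omega_3)}\big).$$

*Proof.* Otherwise there are fields $v^k$ with $[v^k]_{2,1}=1$ and $\|v^k\|_{L^2(\Omega_4)}\ge\varepsilon$, for which both norms in parentheses tend to $0$.

We have $\Delta v^k_j=\partial_i\omega_{ij}(v^k)$. Interior estimates therefore bound $v^k$ in $W^{1,4/3}(\Omega')$, where $\Omega'=\{\frac72<|x|<\frac{11}2\}$. So $F_k=M(1_{\Omega'}\nabla v^k)$ is bounded in $L^{4/3}$. Taking $\rho=(4+F_k(x))^{-1/2}$ in (2.3) gives

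$$|v^k|\le C(4+F_k)^{1/2}\quad\text{on }\Omega_4 .$$

Thus $v^k$ is bounded in $L^{8/3}(\Omega_4)$. By Rellich's theorem and interpolation, a subsequence converges strongly in $L^2(\Omega_4)$, and weakly in $L^2(\Omega_3)$, to some $v\ne0$.

On the simply connected set $\Omega_3$, the limit is curl free and divergence free, and $v_\nu=0$. Hence $v=\nabla h$, with $h$ harmonic and independent of $|x|$. Then $h$ is harmonic on the sphere, so it is constant. This contradicts $v\neq0$. ∎

### 3.4. An almost maximal ball

Define

$$a(x,r)=r^{2-n}\int_{B_r(x)}\Big(\frac{n-2}2|u|^2-nH\Big)=-r^{2-n}\int_{B_r(x)}\big(|u|^2+np\big),$$

and let $a^*=\sup_{x,r}a(x,r)$. This is finite by (2.9). By (3.8),

$$\tfrac{n-2}2|B_1|\,m^2\le a^*+nK. \tag{3.9}$$

Choose a ball with $a(x,r)\ge a^*-K$. After translating and scaling, we may assume it is $B_1(0)$. This changes none of $A,m,K,a^*$, and all the preceding estimates apply to the rescaled solution. Write $a(r)=a(0,r)$.

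Let $\zeta\in C_c^\infty([0,\infty))$ be constant near $0$. Test $\partial_i\partial_j(u_iu_j+p\delta_{ij})=0$ with the compactly supported function whose gradient is $\zeta(|x|)x$. This gives

$$\int\Big(\zeta(|x|)(|u|^2+np)+|x|\zeta'(|x|)(u_\nu^2+p)\Big)=0 .$$

Hence $\int_{B_r}(|u|^2+np)=r\int_{\partial B_r}(u_\nu^2+p)$ for a.e. $r$. The function $a$ is locally absolutely continuous on $(0,\infty)$, and it follows that for a.e. $r$,

$$a(r)=r^{3-n}\int_{\partial B_r}\big(\tfrac12|u|^2-H-u_\nu^2\big), \tag{3.10}$$

$$a'(r)=r^{2-n}\int_{\partial B_r}\big((n-2)u_\nu^2+2H_--2H_+\big). \tag{3.11}$$

Integrate (3.11) over $(1,8)$. Since $a(8)-a(1)\le K$, estimate (3.8) gives

$$\int_{\Omega_1}(u_\nu^2+H_-)\le CK. \tag{3.12}$$

By (3.11) and (3.8) we also have $a(r)\ge a^*-3K$ for $1\le r\le8$. Integrate (3.10) over $(4,5)$, and use (3.9) and (3.12). The result is

$$m^2\le C\|u\|_{L^2(\Omega_4)}^2+CK .$$

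By Lemma 3.4 and (3.12), $\|\omega\|_{L^{4/3}(\Omega_3)}^2\le C(K+K^{3/2})$. Lemma 3.5 with a small $\varepsilon=\varepsilon(n)$ now gives

$$m^2\le C(K+K^{3/2}).$$

Letting $K$ decrease to $C_1A\mu^{1.33}$, we conclude that

$$m^2\le C(A+A^{3/2})(1+A+m)^{1.995}.$$

If $f=0$, take $A=0$ to get $m=0$. In general, either $m\le1+A$ or $m^{0.005}\le C(1+A)^{3/2}$. Thus $m\le C(1+A)^{300}$, and Lemma 3.1 gives $[u]_{4,1}\le C(1+A)^{450}$. ∎

## 4. Proof of Proposition 1.4 for n = 4

Let $P_k$ be the Fourier multiplier with symbol $\vartheta(2^{-k}\xi)$. Here $\vartheta$ is smooth, radial and nonincreasing, equals $1$ on $B_1$, and is supported in $B_2$. Put

$$w_j=(P_j-P_{j-1})u,\qquad d_j=2^j\|w_j\|_2,\qquad\sigma_k=\sum_{j\in\mathbb Z}2^{-|j-k|/3}d_j .$$

For a Schwartz function $\kappa$, Young's inequality and scaling give

$$\|2^{4j}\kappa(2^j\cdot)*h\|_q\le C_{\kappa,q}\,2^{j(3-4/q)}\|h\|_{4/3,\infty}\qquad(\tfrac43<q\le\infty). \tag{4.1}$$

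Apply this with $h=\Delta u\in L^{4/3,\infty}$. It shows that $\sup_jd_j<\infty$, and that each $w_j$ and its derivatives lie in $L^q$ for all $q>4/3$. By Bernstein's inequality,

$$\|\nabla^iw_j\|_q\le C2^{j(i+1-4/q)}d_j\qquad(2\le q\le\infty,\ i=0,1). \tag{4.2}$$

Since $u\in L^{4,\infty}$, we have $P_ku=\sum_{j\le k}w_j$ and $u-P_ku=\sum_{j>k}w_j$.

**Step 1: the flux.** By (4.2),

$$\|P_ku\|_6\le C2^{k/3}\sigma_k,\qquad\|\nabla P_ku\|_3\le C2^{2k/3}\sigma_k,$$

$$\|u-P_ku\|_2\le C2^{-k}\sigma_k,\qquad\|u-P_ku\|_3\le C2^{-k/3}\sigma_k .$$

Put $\pi_k=(u-P_ku)\cdot(u\cdot\nabla)P_ku$. Splitting the transporting field as $P_ku+(u-P_ku)$ gives $\|\pi_k\|_1\le C\sigma_k^3$.

**Step 2: energy in a frequency window.** Let $k<l$ and $w=P_lu-P_ku$. We use that $\int\operatorname{div}V=0$ whenever $V$ and $\operatorname{div}V$ are integrable. Products of $w$ or $\nabla w$ with functions in $L^{2,\infty}$ or $L^{4/3,\infty}$ are integrable. Hence multiplying (2.8) by $w$ gives

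$$\int(-\Delta u)\cdot w=\int g\cdot w+\int u\cdot(u\cdot\nabla)w .$$

Pointwise,

$$u\cdot(u\cdot\nabla)w=\pi_l-\pi_k+\tfrac12\operatorname{div}\Big(\big(w\cdot(P_lu+P_ku)\big)u\Big).$$

The field under the divergence is integrable. So is its divergence, by this identity. The last term therefore integrates to zero.

The symbol of $P_j-P_{j-1}$ takes values in $[0,1]$, so Plancherel's theorem gives $\int(-\Delta u)\cdot w_j\ge cd_j^2$. By (4.1),

$$\Big|\int g\cdot w_j\Big|\le\|(P_{j+1}-P_{j-2})g\|_2\|w_j\|_2\le CAd_j .$$

After Young's inequality, we obtain

$$\sum_{k<j\le l}d_j^2\le C\big(A^2(l-k)+\sigma_k^3+\sigma_l^3\big). \tag{4.3}$$

**Step 3: shrinking the window.** Let $z(N)$ be the supremum of the averages of $d_j^2$ over blocks of $N$ consecutive integers. Then $z(N)\le z(1)<\infty$ and $z(N)\le2z(2N)$.

By Cauchy–Schwarz, $\sigma_k^2\le C\sum_i2^{-|i|/3}d_{k+i}^2$. So the average of $\sigma_k^2$ over any block of length $N$ is at most $Cz(N)$. Given a block, choose $k$ in the adjacent block on its left and $l$ in the adjacent block on its right, with $\sigma_k^2,\sigma_l^2\le Cz(N)$. Then (4.3) gives

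$$z(N)\le C_0A^2+C_0\,z(N)^{3/2}/N. \tag{4.4}$$

We may assume $A>0$; if $f=0$, we let $A\to0$ at the end. Since $z$ is bounded, (4.4) gives $z(N)\le2C_0A^2$ for all large $N$.

Suppose $z(2N)\le2C_0A^2$ and $N\ge8C_0^{3/2}A$. Then $z(N)\le4C_0A^2$, and (4.4) improves this to $z(N)\le2C_0A^2$. By downward induction, this bound holds at the least power of two $N_0\ge\max(1,8C_0^{3/2}A)$. Therefore

$$d_*^2:=\sup_jd_j^2\le N_0\,z(N_0)\le CA^2(1+A).$$

Finally, (4.2) gives $\|P_ku\|_\infty\le C2^kd_*$ and $\|u-P_ku\|_2\le C2^{-k}d_*$. If $d_*=0$, then $u=0$. Otherwise, given $t>0$, take the largest $k$ with $C2^kd_*\le t/2$. Chebyshev's inequality gives $|\{|u|>t\}|\le Cd_*^4t^{-4}$. Hence

$$\|u\|_{4,\infty}\le CA(1+A)^{1/2}.$$

This proves the proposition for $n=4$. ∎

## 5. The pointwise estimate, regularity and uniqueness

From now on $n\ge4$.

**Lemma 5.1.** *Let $u^k\in\mathcal X$ be solutions with forces $f^k$. Suppose $\|f^k\|_{n/3,\infty}\le A$ and $f^k\to f$ in $L^1_{\rm loc}$. Then a subsequence of $u^k$ converges in $L^2_{\rm loc}$ to a solution $u\in\mathcal X$ with force $f$.*

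*Proof.* By Proposition 1.4, (2.7) and (2.1),

$$\|u^k\|_{\mathcal X}+[u^k]_{3,1}+[\nabla u^k]_{3/2,2}\le C_A .$$

Rellich's theorem and interpolation give a subsequence converging in $L^2_{\rm loc}$ and almost everywhere. The weak formulation passes to the limit, and $u\in\mathcal X$ by Fatou's lemma. ∎

**Lemma 5.2.** *For every $\varepsilon>0$, every solution $u\in\mathcal X$ with $\|f\|_{n/3,\infty}\le A$ satisfies*

$$|u|^2\le C\varepsilon\,M(\nabla u)+C_{A,\varepsilon}(Mf)^{2/3}\quad\text{a.e.} \tag{5.1}$$

*Proof.* There is $\delta=\delta(n,A,\varepsilon)>0$ such that $Mf(0)\le\delta$ implies $\langle|u|\rangle_{B_1}\le\varepsilon$. Otherwise we obtain solutions $u^k$ with $\langle|u^k|\rangle_{B_1}>\varepsilon$ and $Mf^k(0)\to0$. Then $f^k\to0$ in $L^1_{\rm loc}$. Lemma 5.1 produces a nonzero solution in $\mathcal X$ with zero force, contradicting Proposition 1.4.

If instead $Mf(0)>\delta$, Proposition 1.4 gives $\langle|u|\rangle_{B_1}\le C_A\le C_A(Mf(0)/\delta)^{1/3}$. Combining the two cases, translating and scaling, we get

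$$\langle|u|\rangle_{B_\rho(x)}\le\varepsilon/\rho+C_{A,\varepsilon}(Mf(x))^{1/3}\qquad\text{for all }x,\rho .$$

Insert this in (2.3) and minimize over $\rho$. ∎

**Proof of Theorem 1.1(b).** We may assume $f\ne0$. By (2.6), almost every point $x_0$ satisfies $0<Mf(x_0)<\infty$ and

$$|u(x_0)|\le C\,I_2|f|(x_0)+C\,I_1(|u|^2)(x_0). \tag{5.2}$$

Translate and scale so that $x_0=0$ and $Mf(0)=1$. We must bound the right side of (5.2) by $C_A$. By (2.2), $I_2|f|(0)\le CA^{2/3}$.

For $\tau>0$ define

$$\mathcal N_\tau(h)=\sup_{r\ge\tau}r^{1/2}\langle|h|^{5/4}\rangle_{B_r}^{4/5}.$$

By (2.1), $T$ and $M$ are bounded for $\mathcal N_\tau$, uniformly in $\tau$. Also $\mathcal N_\tau(|u|^2)<\infty$, because $[u]_{3,1}<\infty$. By (2.7) and (2.2),

$$|\nabla u|\le|T(u\otimes u)|+CA^{1/3}(Mf)^{2/3}. \tag{5.3}$$

Combining this with (5.1) gives

$$\mathcal N_\tau(|u|^2)\le C\varepsilon\,\mathcal N_\tau(|u|^2)+C_{A,\varepsilon}\,\mathcal N_\tau\big((Mf)^{2/3}\big).$$

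By (2.4) and the bound $\|Mf\|_{n/3,\infty}\le CA$,

$$\langle(Mf)^{5/6}\rangle_{B_r}^{4/5}\le C\min(1,A^{2/3}r^{-2}).$$

So $\mathcal N_\tau((Mf)^{2/3})\le C_A$. Fix $\varepsilon=\varepsilon(n)$ with $C\varepsilon\le\frac12$, absorb the first term, and let $\tau\to0$. Together with Proposition 1.4, this gives

$$\langle|u|^2\rangle_{B_r}\le C_A\min(r^{-1/2},r^{-2})\qquad(r>0).$$

Hence $I_1(|u|^2)(0)\le C\sum_{j\in\mathbb Z}2^j\langle|u|^2\rangle_{B_{2^j}}\le C_A$. ∎

**Proof of Theorem 1.1(c).** Estimate (1.3) and the maximal theorem give $\|u\|_{3q}\le C_A\|f\|_q^{1/3}$. Then (5.3) gives $\|\nabla u\|_{3q/2}\le C_A\|f\|_q^{2/3}$. By (2.7) and Hölder's inequality, $\|\nabla^2u\|_q\le C_A\|f\|_q$. The proof for weak norms is identical.

Suppose $f$ is bounded on $B_{2R}(x_0)$. Then on $B_R(x_0)$,

$$Mf\le\|f\|_{L^\infty(B_{2R}(x_0))}+CAR^{-3},$$

so $u$ is bounded there by (1.3).

The usual bootstrap now applies. In (2.6), split $f$ and $u\otimes u$ with a smooth cutoff supported in $B_R(x_0)$. In the interior of the set where the cutoff equals $1$, the far parts contribute smooth functions with derivatives controlled by $C_A$. For the near parts, on successively smaller balls, the Calderón–Zygmund estimates give first $\nabla u\in L^q$ and then $\nabla^2u\in L^q$, for all $q<\infty$. If $f\in C^{k,\alpha}$, repeated Schauder estimates give $u\in C^{k+2,\alpha}$. All bounds depend only on $n$, $A$, $R$, the exponents and the local norm of $f$. ∎

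**Proof of Theorem 1.1(d).** Let $\|f\|_{n/3,\infty}\le\varepsilon_n\le1$, and let $u,v\in\mathcal X$ be solutions. By (1.3) with $A=1$, both have $L^{n,\infty}$ norm at most $C\varepsilon_n^{1/3}$. By (2.6),

$$|u-v|\le CI_1\big((|u|+|v|)\,|u-v|\big).$$

Since $I_1$ maps $L^{n/2,\infty}$ to $L^{n,\infty}$, we get $\|u-v\|_{n,\infty}\le C\varepsilon_n^{1/3}\|u-v\|_{n,\infty}$. For small $\varepsilon_n$ this forces $u=v$. ∎

## 6. Existence

**Proof of Theorem 1.1(a).** Let $f$ be $G$-invariant; the trivial group is allowed. By (1.3), it suffices to find a $G$-invariant solution in $\mathcal X$.

*Step 1: $G$ contains some $(\lambda,Q)$ with $\lambda>1$, and $|f|\le L|x|^{-3}$.*

Let $Y$ be the Banach space of continuous $G$-invariant fields on $\mathbb R^n\setminus\{0\}$, with norm

$$\|v\|_Y=\sup_{x\ne0}|x||v(x)|=\max_{1\le|x|\le\lambda}|x||v(x)| .$$

Put $\Phi(v)=\Gamma*f-\mathcal B(v,v)$. This field is $G$-invariant, because $\Gamma(sOx)=s^{2-n}O\Gamma(x)O^T$ for all $s>0$ and $O\in O(n)$.

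Since $n\ge4$, both $I_2(|x|^{-3})$ and $I_1(|x|^{-2})$ are finite multiples of $|x|^{-1}$. Hence

$$\|\Phi(v)\|_Y\le C(L+\|v\|_Y^2),\qquad\|\Phi(v)-\Phi(w)\|_Y\le C(\|v\|_Y+\|w\|_Y)\|v-w\|_Y .$$

The densities $f$ and $v\otimes v$ are bounded away from the origin. Standard potential estimates therefore show that $\Phi$ maps bounded subsets of $Y$ to bounded subsets of $C^{1/2}(\{1\le|x|\le\lambda\})$. So $\Phi:Y\to Y$ is continuous and compact.

Suppose $v=t\Phi(v)$ with $0<t\le1$. Then $tv\in L^{n,\infty}$ satisfies (2.6) with force $t^2f$. Since $M(|x|^{-3})\le C|x|^{-3}$, estimate (1.3) gives $\|tv\|_Y\le C_Lt^{2/3}$. Consequently

$$\|v\|_Y\le Ct\,(L+\|v\|_Y^2)\le C_L\,t\,(1+t^{-2/3})\le 2C_L .$$

The Leray–Schauder theorem gives a fixed point of $\Phi$. By Lemma 2.1 it is a solution.

*Step 2: $G$ is as in Step 1, and $f$ is general.*

The forces $f^k=f\,1_{\{|x|^3|f|\le k\}}$ are $G$-invariant. They satisfy $|f^k|\le|f|$ and converge to $f$ in $L^1_{\rm loc}$. Apply Step 1 and Lemma 5.1. Invariance passes to the limit.

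*Step 3: $G\subset\{1\}\times O(n)$.*

We approximate $f$ by discretely self-similar forces with large scaling factors. Put

$$h_k=f\,1_{\{|f|\le k,\ 1/k<|x|<k\}},\qquad f^k(x)=\sum_{j\in\mathbb Z}\lambda_k^{3j}h_k(\lambda_k^jx),$$

where $\lambda_k>k^2$ will be chosen large. The summands live on disjoint annuli. The force $f^k$ is invariant under the group generated by $G$ and $(\lambda_k,\mathrm{Id})$.

Let $\gamma(t)=t^{n/3}|\{|h_k|>t\}|$. Then $\gamma(t)\le\min(A^{n/3},|B_k|t^{n/3})$, and $\gamma(t)=0$ for $t\ge k$. Therefore

$$t^{n/3}|\{|f^k|>t\}|=\sum_{j\in\mathbb Z}\gamma(t\lambda_k^{-3j})\le A^{n/3}+|B_k|\,k^{n/3}\sum_{i\ge1}\lambda_k^{-ni}.$$

Here we used the first bound on $\gamma$ for the largest argument below $k$, and the second bound for the smaller arguments. The summands of $f^k$ with $j<0$ vanish on $B_k$, so

$$\|f^k-h_k\|_{L^1(B_k)}\le\|h_k\|_1\sum_{j\ge1}\lambda_k^{(3-n)j}.$$

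Choose $\lambda_k$ so large that $\|f^k\|_{n/3,\infty}\le A+1$ and the last quantity is at most $1/k$. Then $f^k\to f$ in $L^1_{\rm loc}$. Step 2 gives a $G$-invariant solution for each $f^k$, and Lemma 5.1 gives one for $f$. ∎

**Proof of Corollary 1.3.** We have $\|f\|_{n/3,\infty}\le CL$ and $Mf\le CL|x|^{-3}$. Apply Theorem 1.1(a) and (b). In the discretely self-similar case, take $G=\{(\lambda^j,\mathrm{Id}):j\in\mathbb Z\}$. ∎

**Proof of Corollary 1.2.** By (1.2), $\|f\|_{n/3,\infty}\le\|f\|_{L^{n/3}(S^{n-1})}$. Apply Theorem 1.1(a) with $G=(0,\infty)\times\{\mathrm{Id}\}$. Part (c) with weak norms and $q=n/3$, together with (1.2), gives $u|_{S^{n-1}}\in W^{2,n/3}$. The Hölder estimate follows from the local bounds in the proof of (c). Uniqueness is part (d).

It remains to check that a solution $v\in L^{n,\infty}$ on $\mathbb R^n\setminus\{0\}$ is a solution on $\mathbb R^n$. Let $\zeta\in C_c^\infty(B_2)$ equal $1$ on $B_1$. Multiplying a scalar test function by $1-\zeta(x/\epsilon)$ creates an error $O(\epsilon^{n-2})$ in the divergence condition. So $\operatorname{div}v=0$ on $\mathbb R^n$.

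Let $\varphi$ be a divergence-free test field. By the Poincaré lemma, $\varphi=\operatorname{div}\Psi$ for a smooth antisymmetric matrix field $\Psi$ with $\Psi(0)=0$. The field $\varphi_\epsilon=\operatorname{div}(\zeta(x/\epsilon)\Psi)$ is divergence free, is supported in $B_{2\epsilon}$, and satisfies $|\nabla^i\varphi_\epsilon|\le C_\varphi\epsilon^{-i}$ for $i\le2$. The field $\varphi-\varphi_\epsilon$ vanishes near $0$, so it is an admissible test field. The contribution of $\varphi_\epsilon$ to the weak formulation is $O(\epsilon^{n-3})$, which tends to $0$. ∎

## References

1. J. Bang, C. Gui, H. Liu, Y. Wang, C. Xie, *On the existence of self-similar solutions to the steady Navier–Stokes equations in high dimensions*, arXiv:2510.10488.
2. J. Bang, C. Gui, H. Liu, Y. Wang, C. Xie, *Rigidity of steady solutions to the Navier–Stokes equations in high dimensions and its applications*, arXiv:2306.05184.
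3. Y. Chen, W. Wang, X. Wang, G. Yang, J. Yu, *Critical Morrey rigidity and removable singularities for five-dimensional stationary Navier–Stokes flows*, arXiv:2608.29664.
4. A. Cheskidov, P. Constantin, S. Friedlander, R. Shvydkoy, *Energy conservation and Onsager's conjecture for the Euler equations*, Nonlinearity 21 (2008).
5. F. Chiarenza, M. Frasca, *A remark on a paper by C. Fefferman*, Proc. Amer. Math. Soc. 108 (1990).
6. R. Coifman, R. Rochberg, *Another characterization of BMO*, Proc. Amer. Math. Soc. 79 (1980).
7. C. Fefferman, *The uncertainty principle*, Bull. Amer. Math. Soc. 9 (1983).
8. J. Frehse, M. Růžička, *On the regularity of the stationary Navier–Stokes equations*, Ann. Scuola Norm. Sup. Pisa 21 (1994), 63–95; *Existence of regular solutions to the steady Navier–Stokes equations in bounded six-dimensional domains*, ibid. 23 (1996), 701–719.
9. C. Gui, H. Liu, Y. Wang, C. Xie, *Self-similar solutions to the steady Navier–Stokes equations in arbitrarily high dimensions*, arXiv:2610.09840.
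10. C. Gui, H. Liu, Y. Wang, C. Xie, *Rigidity of stationary Navier–Stokes solutions with transverse bound in dimensions five and higher*, arXiv:2609.26323.
11. L. I. Hedberg, *On certain convolution inequalities*, Proc. Amer. Math. Soc. 36 (1972).
12. K. Kaneko, H. Kozono, S. Shimizu, *Stationary solution to the Navier–Stokes equations in the scaling invariant Besov space and its regularity*, Indiana Univ. Math. J. 68 (2019).
13. H. Kozono, M. Yamazaki, *The stability of small stationary solutions in Morrey spaces of the Navier–Stokes equation*, Indiana Univ. Math. J. 44 (1995).
14. O. A. Ladyzhenskaya, V. A. Solonnikov, *Determination of solutions of boundary value problems for stationary Stokes and Navier–Stokes equations having an unbounded Dirichlet integral*, Zap. Nauchn. Sem. LOMI 96 (1980).
15. Y. Y. Li, Z. Yang, *Regular solutions of the stationary Navier–Stokes equations on high dimensional Euclidean space*, Comm. Math. Phys. (2022), arXiv:2101.03640.
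16. Q. Ma, *Homogeneous solutions of the stationary Navier–Stokes equations in arbitrary dimension*, arXiv:2610.11301.
17. T. V. Phan, N. C. Phuc, *Stationary Navier–Stokes equations with critically singular external forces: existence and stability results*, Adv. Math. 241 (2013).
18. Z. Shi, *Self-similar solutions of stationary Navier–Stokes equations*, J. Differential Equations 264 (2018).
19. M. Struwe, *Regular solutions of the stationary Navier–Stokes equations on $\mathbb R^5$*, Math. Ann. 302 (1995).
20. W. Wang, G. Yang, *Regular solutions of the stationary Navier–Stokes equations in arbitrarily high dimensions*, arXiv:2609.24206.
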